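\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cn}{\mathrm{cn}}

\begin{document}
\title{An excluded minor theorem for DAG-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B_t$ be the complete binary out-tree of height $t$ together with an arc from each leaf to each of its proper ancestors. We prove that these digraphs are the only obstruction to small DAG-width. There is a function $f$ such that every digraph of DAG-width at least $f(t)$ contains $B_t$ as a half-integral butterfly minor, that is, a minor in which each vertex may be used twice. Conversely, every digraph containing $B_t$ in this way has DAG-width at least $t/2$. This is the counterpart for DAG-width of the excluded grid theorem. We also prove that half-integrality cannot be avoided: with ordinary butterfly minors, no finite list of obstructions gives such a theorem.\\

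\noindent{\bf Keywords:} DAG-width, excluded minor, butterfly minor, directed tree-width, cops and robber game
\end{abstract}

\section{Introduction}

We use the terminology of \cite{bang2009}. Paths and cycles are directed, and a path may consist of a single vertex. We identify a set $X$ of vertices of a digraph $D$ with the subdigraph it induces, and call $X$ {\bf strong} if it is non-empty and strongly connected. The {\bf boundary} $\partial X$ is the set of vertices outside $X$ which have an in-neighbour in $X$. For disjoint sets $X,Y$, an $(X,Y)$-path is a path from $X$ to $Y$ with no internal vertex in $X\cup Y$. The complete binary tree of height $t$ has $2^t$ leaves. A node $v$ of a rooted tree is {\bf below} $u$, and $u$ is an {\bf ancestor} of $v$, if $u$ lies on the path from the root to $v$. Here $u=v$ is allowed. The digraph $B_t$ is obtained from the complete binary tree of height $t$ by directing all edges away from the root and adding an arc from each leaf to each of its $t$ proper ancestors.

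DAG-width \cite{berwanger,obdrzalek} is one of the main directed analogues of tree-width. When it is bounded, parity games and the $k$-linkage problem can be solved in polynomial time, so one wants to know what a digraph of large DAG-width must contain. Bang-Jensen and Larsen \cite{larsen} proved that it must contain a long cycle: the DAG-width of a digraph which is not acyclic is at most its circumference. See also Kintali \cite{kintali}, and Birmel\'e \cite{birmele} for the undirected case. They deduced that it must also contain many disjoint cycles of length at least 3. Neither condition forces large DAG-width.

For tree-width the corresponding question is answered completely by the excluded grid theorem \cite{robertson}. For directed tree-width it is answered by the directed grid theorem of Kawarabayashi and Kreutzer \cite{grid}, which was preceded by a half-integral version \cite{halfgrid}. There is also such a theorem for cycle rank \cite{cyclerank}. For DAG-width, grids are not enough. Berwanger et al.\ \cite{berwanger} observed that binary trees with arcs back to ancestors, of which $B_t$ is a variant, have bounded directed tree-width and unbounded DAG-width. To our knowledge no complete set of obstructions has been found.

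In this paper we show that this example is the only one. A class of digraphs has bounded DAG-width if and only if it excludes some $B_t$ as a half-integral butterfly minor (Theorem \ref{main}). We also show that the word half-integral is needed, in a strong sense. There are digraphs of arbitrarily large DAG-width in which all butterfly minors up to any prescribed order have DAG-width below an absolute constant (Theorem \ref{nolist}).

The proof uses the directed grid theorem and a theorem of Amiri et al.\ \cite{amiri} on weakly monotone strategies. Both are stated in Section \ref{defs}. In Section \ref{game} we replace the cops and robber game by a simpler game. In Section \ref{havens} we use that game to find a large binary tree of nested strong sets, and in Section \ref{trees} we find $B_t$ inside this tree.

\section{DAG-width: definitions and some results}\label{defs}

We define DAG-width through the cops and robber game. At the start no cop is on the digraph and the robber chooses a vertex. In each round the cops, who occupy a set $X$, announce a new set $X'$. The robber then runs along a path in $D-(X\cap X')$ to a vertex outside $X'$, and he is caught if he cannot do so. Let $\cn(D)$ be the least $k$ such that the cops can catch the robber using sets of size at most $k$. A strategy for the cops is {\bf monotone} if the set of vertices which the robber can reach never gains a vertex.

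\begin{theorem}[\cite{berwanger,obdrzalek}]
The DAG-width of $D$ is the least number of cops who have a monotone winning strategy on $D$.
\end{theorem}

In particular the DAG-width is at least $\cn(D)$. It equals the maximum DAG-width of a strong component, it does not increase when we pass to a subdigraph, and it drops by at most one when we delete a vertex.

The following notions are from \cite{amiri}. The robber is {\bf shy} if in every round he must stay in his strong component of $D-(X\cap X')$. A cop who lands in the robber's current strong component of $D-X$ is a {\bf chaser}. A strategy is {\bf weakly monotone} if, once a chaser has landed on a vertex, there is in no later round a path in $D-(X\cap X')$ from the robber to that vertex.

\begin{theorem}[\cite{amiri}]\label{weak}
If $k$ cops have a weakly monotone winning strategy against a shy robber on $D$, then $D$ has DAG-width $O(k^2)$.
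\end{theorem}

A {\bf haven} of order $c+1$ assigns to each set $Y$ of at most $c$ vertices a strong component $\beta(Y)$ of $D-Y$, in such a way that $\beta(Y')\subseteq\beta(Y)$ whenever $Y\subseteq Y'$. A digraph with such a haven has directed tree-width at least $c$ \cite{johnson}. The directed grid theorem, in its form for subdivided cylindrical walls, therefore gives the following.

\begin{theorem}[\cite{johnson,grid}]\label{wall}
For every $N$ there is an integer $c(N)\geq 1$ such that every digraph with a haven of order $c(N)+1$ contains disjoint cycles $C_1,\ldots,C_N$ and disjoint paths $P_1,Q_1,\ldots,P_N,Q_N$ as follows. Each of the paths intersects each of the cycles in a subpath. Each $P_i$ meets $C_1,\ldots,C_N$ in this order and each $Q_i$ meets them in the reverse order. Each cycle meets $P_1,Q_1,\ldots,P_N,Q_N$ in this cyclic order.
\end{theorem}

\begin{definition}
A {\bf model} of a digraph $H$ in $D$ assigns to each $x\in V(H)$ a {\bf root} $r_x\in V(D)$, an {\bf in-set} $I_x$ and an {\bf out-set} $O_x$, both containing $r_x$, such that
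\begin{description}
\item[\textnormal{M1)}] every vertex of $I_x$ can reach $r_x$ inside $I_x$, and $r_x$ can reach every vertex of $O_x$ inside $O_x$;
\item[\textnormal{M2)}] for every arc $xy$ of $H$, either $O_x$ meets $I_y$ or $D$ has an arc from $O_x$ to $I_y$.
\end{description}
The {\bf congestion} of the model is the largest number of times that a vertex occurs in the list of sets $\{r_x\}$, $I_x-r_x$, $O_x-r_x$, $x\in V(H)$. We call $H$ a {\bf butterfly minor} of $D$ if it has a model of congestion one, and a {\bf half-integral butterfly minor} if it has a model of congestion at most two.
\end{definition}

Congestion one gives the usual description of butterfly minors by in-trees and out-trees.

\begin{lemma}\label{lower}
If $H$ has a model of congestion $\rho$ in $D$, then $\cn(H)\leq\rho\cdot\cn(D)$. Furthermore, $\cn(B_t)\geq t$.
\end{lemma}

\begin{proof}
For $X\subseteq V(D)$ let $X^*$ be the set of those $x\in V(H)$ for which $I_x\cup O_x$ meets $X$. Then $|X^*|\leq\rho|X|$. The cops in $H$ regard a robber on $x$ as a robber on $r_x$ in $D$, and they occupy $X^*$ when a winning strategy in $D$ occupies $X$. A path from $x$ to $y$ in $H-(X^*\cap X'^*)$ gives a path from $r_x$ to $r_y$ in $D-(X\cap X')$, and $y\notin X'^*$ implies $r_y\notin X'$. Hence the robber in $H$ cannot escape forever.

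From a leaf $\ell$ of $B_t$ we can go to any proper ancestor and then down to a leaf through the child which is not an ancestor of $\ell$. This gives $t$ paths to other leaves, and they are disjoint apart from $\ell$. Against fewer than $t$ cops the robber can always use one of them to run to a free leaf.
\end{proof}

\begin{lemma}\label{complete}
If $D$ has a haven of order $c(N)+1$, then every digraph on at most $N$ vertices is a half-integral butterfly minor of $D$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{wall}. Let $r_i$ be the last vertex of $Q_i\cap C_i$ and let $O_i=V(C_i)$. Let $I_i$ consist of the part of $Q_i$ up to $r_i$, the part of $P_i$ up to its first vertex on $C_i$, and the part of $C_i$ from that vertex to $r_i$. The sets $I_i$ are disjoint, the sets $O_i$ are disjoint, and every $O_j$ meets every $I_i$. So we have a model of the complete digraph on $N$ vertices with congestion at most two.
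\end{proof}

\section{An elimination game}\label{game}

Let $C$ and $W$ be disjoint subsets of a set $G\subseteq V(D)$. We denote by $\lambda_G(C,W)$ the maximum number of $(C,W)$-paths in $G$ which are pairwise disjoint outside $C$. By Menger's theorem this is the minimum size of a subset of $G-C$ which meets all $(C,W)$-paths in $G$. It follows that
\begin{equation}\label{mono}
\lambda_{G'}(C',W')\leq\lambda_G(C,W)\quad\mbox{whenever }G'\subseteq G,\ C'\subseteq C\mbox{ and }W'\subseteq W.
\end{equation}
A family of strong sets is {\bf hereditary} if it contains all strong subsets of its members.

\begin{definition}
Let $\cS$ be a hereditary family and let $G\subseteq V(D)$. A {\bf position} of the {\bf elimination game} on $G$ is a pair $(C,W)$, where $W\subseteq G$ and $C$ is a strong component of $G-W$. Its {\bf cost} is $\lambda_G(C,W)$. The robber chooses a first position of the form $(C,\emptyset)$.

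The game ends at $(C,W)$ if $C\in\cS$. Otherwise the cops choose a vertex $v\in C$. If $C=\{v\}$ the game ends. If not, the robber chooses a strong component $C'$ of $C-v$ and the next position is $(C',W+v)$.

We let $e_{\cS}(G)$ be the least $k$ such that the cops can keep the cost of all positions at most $k$, with $e_{\cS}(\emptyset)=0$. We write $e(D)$ for $e_{\emptyset}(V(D))$.
\end{definition}

For $\cS=\emptyset$ this is a reformulation of the weakly monotone game of \cite{amiri}. The family $\cS$ will let us discard strong sets which are poorly connected to what we have already built.

Suppose that $(C,W)$ is a position on $G$ and $(C',W')$ is a position on $C$. Then $(C',W\cup W')$ is a position on $G$. A path in $G-W$ from $C'$ to $W'$ stays inside $C$, so
\begin{equation}\label{add}
\lambda_G(C',W\cup W')\leq\lambda_G(C',W)+\lambda_C(C',W')\leq\lambda_G(C,W)+\lambda_C(C',W').
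\end{equation}

\begin{lemma}\label{basic}
Let $\cS$ be hereditary and let $G\subseteq V(D)$.
\begin{description}
\item[\textnormal{a)}] If $G'\subseteq G$, then $e_{\cS}(G')\leq e_{\cS}(G)$. Moreover $e_{\cS}(G)$ is the maximum of $e_{\cS}$ over the strong components of $G$.
\item[\textnormal{b)}] $e_{\cS}(G)\leq e_{\cS}(G-Y)+|Y|$ for every set $Y$.
\item[\textnormal{c)}] Let $\emptyset=X_0\subseteq X_1\subseteq\cdots\subseteq X_m=G$. If $|G\cap\partial X_i|\leq c$ and $e_{\cS}(X_i-X_{i-1})\leq h$ for all $i\geq1$, then $e_{\cS}(G)\leq h+2c$.
\end{description}
\end{lemma}

\begin{proof}
a) At a position $(C',W')$ on $G'$ the cops keep in mind a position $(C,W)$ of an optimal play on $G$, with $C'\subseteq C$ and $W'\subseteq W$. If the optimal strategy chooses a vertex of $C'$, they choose it too. If it chooses another vertex $v$, they only replace $(C,W)$ by $(C'',W+v)$, where $C''$ is the strong component of $C-v$ containing $C'$. The first claim follows from (\ref{mono}) and the fact that $\cS$ is hereditary. The second claim follows from the first and (\ref{add}).

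b) The cops choose vertices of $Y$ as long as the robber's set contains one. Then they use a) and (\ref{add}).

c) The cops play in stages $i=m,m-1,\ldots,1$. Stage $i$ begins at a position $(C,W)$ with $C\subseteq X_i$ and $W\cap X_i=\emptyset$, which has cost at most $c$. The cops choose vertices of $\partial X_{i-1}$ as long as the robber's set contains one, and the cost stays at most $2c$. After this the robber's set, being strong, lies either in $X_{i-1}$ or in $X_i-X_{i-1}$. In the first case stage $i-1$ begins. In the second case the cops finish with cost at most $2c+h$, by a) and (\ref{add}).
\end{proof}

\begin{lemma}\label{dagw}
The DAG-width of $D$ is $O((e(D)+1)^2)$.
\end{lemma}

\begin{proof}
Let $k=e(D)$. By Theorem \ref{weak} it suffices to give a weakly monotone strategy for $2k+1$ cops against a shy robber. The cops follow an optimal strategy for the elimination game. At a position $(C,W)$ the robber is in $C$, the set $W$ consists of the vertices on which chasers have landed, and the cops occupy a set $Z\subseteq V(D)-C$ of size at most $k$ which meets all $(C,W)$-paths. Then $C$ is a strong component of $D-Z$.

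The cops first add a chaser on the vertex $v$ given by the strategy. If the robber is not caught, he moves to a strong component $C'$ of $C-v$. Next they add cops on a set $Z'\subseteq V(D)-C'$ of size at most $k$ which meets all $(C',W+v)$-paths. None of these cops is a chaser. Finally they lift all cops outside $Z'$. In each of the three rounds the cops who stay in place block all paths from the robber to the vertices of earlier chasers.
\end{proof}

\section{Digraphs without a large haven}\label{havens}

Throughout this section $c\geq 1$ is an integer, $D$ is a digraph with no haven of order $c+1$, and $\cS$ is a hereditary family.

The first lemma finds two sets on which the game is still hard and which are separated in both directions. Its proof combines the uncrossing argument of Bienstock and Seymour \cite{crusade} with the idea of a blockage \cite{forest,erde}.

\begin{lemma}\label{two}
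Let $h\geq c$ and let $U\subseteq V(D)$ satisfy $e_{\cS}(U)>h+2c$. Then there are a set $Y$ of at most $c$ vertices and disjoint strong sets $A,B\subseteq U-Y$ such that $e_{\cS}(A),e_{\cS}(B)>h$ and $D-Y$ has no path from $A$ to $B$ or from $B$ to $A$.
\end{lemma}

\begin{proof}
Call $X\subseteq V(D)$ {\bf light} if $e_{\cS}(X\cap U)\leq h$, and {\bf heavy} otherwise. Subsets of light sets are light, and so are all sets of size at most $c$. Call $X$ {\bf small} if there is a sequence $\emptyset=X_0,X_1,\ldots,X_m=X$ such that $|\partial X_i|\leq c$ and $X_i-X_{i-1}$ is light for all $i\geq 1$. Thus
\begin{equation}\label{small}
\mbox{if $X$ is small, $|\partial X'|\leq c$ and $X'-X$ is light, then $X'$ is small.}
\end{equation}

We claim that $V(D)$ is not small. Suppose it is. Among the sequences of some fixed length which show this, choose one with $\sum|\partial X_i|$ minimum and, subject to that, with $\sum|X_i|$ minimum. Let $2\leq i<m$. We have $|\partial(X_{i-1}\cup X_i)|\geq|\partial X_i|$, since otherwise we could replace $X_i$ by the union. The function $X\mapsto|\partial X|$ is submodular, so $|\partial(X_{i-1}\cap X_i)|\leq|\partial X_{i-1}|$. We can therefore replace $X_{i-1}$ by the intersection, and minimality gives $X_{i-1}\subseteq X_i$. So the sequence is nested. Lemma \ref{basic}c), applied to the sets $X_i\cap U$, gives $e_{\cS}(U)\leq h+2c$, a contradiction.

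By Lemma \ref{basic}a) it is enough to find a set $Y$ of size at most $c$ such that $D-Y$ has two heavy strong components neither of which can reach the other. Suppose there is none. Then for each $Y$ of size at most $c$ the heavy strong components of $D-Y$ are linearly ordered by reachability. Call $X\subseteq V(D)-Y$ {\bf $Y$-closed} if $\partial X\subseteq Y$, and let $R_Y(K)$ be the set of vertices reachable from $K$ in $D-Y$.

Let $X$ be $Y$-closed and not small. Then $X$ contains a heavy strong component of $D-Y$. If $K$ is the first of these, then $X-R_Y(K)$ is light, so $R_Y(K)$ is not small by (\ref{small}). This applies to $X=V(D)-Y$, which is not small by the claim and (\ref{small}). We may therefore let $\beta(Y)$ be the last heavy strong component $K$ of $D-Y$ for which $R_Y(K)$ is not small. We have shown that every $Y$-closed set which is not small contains $\beta(Y)$.

Now let $Y\subseteq Y'$ with $|Y'|\leq c$, and put $R=R_Y(\beta(Y))$. The set $R-Y'$ is $Y'$-closed, and it is not small by (\ref{small}). Hence $\beta(Y')\subseteq R$. The set $R-\beta(Y)$ is $Y$-closed and does not contain $\beta(Y)$, so it is small. If $\beta(Y')\not\subseteq\beta(Y)$, then $R_{Y'}(\beta(Y'))$ is a subset of $R-\beta(Y)$ and is small by (\ref{small}), which is impossible. So $\beta$ is a haven of order $c+1$, a contradiction.
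\end{proof}

The next lemma shows that a path can be rerouted so that it leaves a hard set untouched.

\begin{lemma}\label{avoid}
Let $h\geq c$, let $U$ be strong with $e_{\cS}(U)>h+4c$, and let $P$ be a path in $D$. Then $V(P)\cup U$ contains a path with the same first and last vertices as $P$ which avoids some strong set $U'\subseteq U$ with $e_{\cS}(U')>h$.
\end{lemma}

\begin{proof}
We may assume that $P$ meets $U$. Let $a$ and $b$ be its first and last vertices in $U$. It suffices to find a suitable path from $a$ to $b$ in $U$, so from now on all paths and boundaries are taken in $U$. Suppose that every path from $a$ to $b$ meets every strong set $U'\subseteq U$ with $e_{\cS}(U')>h$.

A {\bf cut} is an inclusion-minimal set $Z\subseteq U-\{a,b\}$ which meets all paths from $a$ to $b$. Let $R(Z)$ be the set of vertices reachable from $a$ in $U-Z$. By minimality $\partial R(Z)=Z$, and every vertex of $Z$ can reach $b$ outside $R(Z)$. Take a maximal chain $R_1\subset\cdots\subset R_m$, possibly with $m=0$, of sets $R(Z)$ with $|Z|\leq c$. Put $R_0=\emptyset$ and $R_{m+1}=U$. By Lemma \ref{basic}c) there is an $i$ with $e_{\cS}(R_{i+1}-R_i)>h+2c$. Apply Lemma \ref{two} to $R_{i+1}-R_i$ to get $Y$, $A$ and $B$.

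We may assume that $a$ can reach $A$ while avoiding $B$. Then every path from $A$ to $b$ meets $B$, since otherwise some path from $a$ to $b$ would avoid $B$. It follows that $B$ can reach $b$ while avoiding $A$, and hence that every path from $a$ to $B$ meets $A$. Consequently:
\begin{equation}\label{inner}
\begin{array}{l}
\mbox{an internal vertex of an $(A,B)$-path cannot be reached from $a$ while avoiding $A$,}\\
\mbox{and it cannot reach $b$ while avoiding $B$.}
\end{array}
\end{equation}
In particular no such vertex lies in $\{a,b\}\cup R_i\cup\partial R_{i+1}$. So all $(A,B)$-paths lie in $R_{i+1}-R_i$.

Let $Z$ be a minimal subset of $Y$ which meets all $(A,B)$-paths. Every vertex of $Z$ is an internal vertex of an $(A,B)$-path that meets $Z$ nowhere else. Hence $Z\subseteq R_{i+1}-R_i$. By (\ref{inner}), $a$ can reach $A$ in $U-Z$ and $B$ can reach $b$ in $U-Z$. As every path from $a$ to $b$ contains an $(A,B)$-path, $Z$ is a cut, and $R(Z)$ contains $A$ and is disjoint from $B$.

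Since $Z\cap R_i=\emptyset$ we have $R_i\subseteq R(Z)$. Every vertex of $\partial R_{i+1}$ can reach $b$ outside $R_{i+1}$, and thus in $U-Z$. So $R(Z)\subseteq R_{i+1}$. Therefore $R(Z)$ lies strictly between $R_i$ and $R_{i+1}$, contradicting the maximality of the chain.
\end{proof}

Suppose we are given a strong set $G$, disjoint strong sets $G_0,G_1\subseteq G$, and vertices $a_0\in G_0$ and $a_1\in G_1$. A vertex $z\in G-(G_0\cup G_1)$ is a {\bf fork} if, for both $i=0$ and $i=1$, some path in $G$ from $z$ to $a_i$ meets $G_0\cup G_1$ only in $a_i$. The following lemma builds one level of our tree.

\begin{lemma}\label{step}
Let $q\geq1$ and $h\geq\max\{q,900c^4\}$ be integers. Let $G$ be strong with $e_{\cS}(G)>6h$, and let $a\in G$. Then there are a hereditary family $\cS'\supseteq\cS$, a set $Y$ of at most $c$ vertices, disjoint strong sets $G_0,G_1\subseteq G-Y$ and vertices $a_0\in G_0$, $a_1\in G_1$ such that the following hold, where $S$ is the set of forks.
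\begin{description}
\item[\textnormal{i)}] $e_{\cS'}(G_0),e_{\cS'}(G_1)>h$.
\item[\textnormal{ii)}] $D-Y$ has no path from $G_0$ to $G_1$ or from $G_1$ to $G_0$.
\item[\textnormal{iii)}] $a\in S$.
\item[\textnormal{iv)}] $\lambda_G(C',S)\geq q$ for every strong set $C'\subseteq G_0\cup G_1$ which is not in $\cS'$.
\end{description}
\end{lemma}

\begin{proof}
We first define $\cS'$. Consider the game on $G$ with respect to $\cS$. Call a position {\bf lost} if, starting there, the cops cannot keep the cost at most $6h$. The position $(G,\emptyset)$ is lost and has cost 0. Among the lost positions of cost at most $q+2h$, choose $(C,W)$ with $|C|$ minimum. Note that $C\notin\cS$. Let $Z\subseteq G-C$ be a set of size at most $q+2h$ which meets all $(C,W)$-paths in $G$. Let $\cS'$ consist of the members of $\cS$ and all strong sets $C'\subseteq C$ with $\lambda_G(C',Z)<q$. This family is hereditary by (\ref{mono}).

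We claim that $e_{\cS'}(C)>2h$. Suppose not. From $(C,W)$ let the cops choose any vertex $v\in C$, and then follow an optimal strategy for $C-v$ with respect to $\cS'$. Every later position is of the form $(C',W\cup W')$ with $\lambda_C(C',W')\leq2h+1$. By (\ref{add}) its cost is at most $q+4h+1\leq6h$. Unless the game on $G$ ends, the play reaches such a position with $\lambda_G(C',Z)<q$. Every $(C',W)$-path in $G$ meets $Z$, so $\lambda_G(C',W)\leq q-1$. By (\ref{add}) this position has cost at most $q+2h$. Since $|C'|<|C|$, it is not lost. But then $(C,W)$ is not lost either, and the claim is proved.

Next we move away from $Z$ by deleting few vertices. For every vertex set $T$ there is a set $Y'$ of size at most $c$ such that no strong component of $D-Y'$ contains more than half of $T$. Otherwise the components containing more than half of $T$ would form a haven (see \cite{reed}). Start with $K=G$ and repeat the following $s=\lfloor\log_2 3h\rfloor+1$ times. Take such a set $Y'$ for $T=K\cap Z$, and replace $K$ by a strong component $K'$ of $K-Y'$ with $e_{\cS'}(K'\cap C)\geq e_{\cS'}(K\cap C)-c$. This component exists by Lemma \ref{basic}. As $|Z|\leq3h$, we end with a set $\Gamma\subseteq G$ and a strong component $K$ of $G-\Gamma$ such that
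\[
|\Gamma|\leq cs,\qquad K\cap Z=\emptyset,\qquad e_{\cS'}(K\cap C)>2h-cs.
\]

Let $U$ be a strong component of $K\cap C$ with the largest value of $e_{\cS'}$. For each $z\in\Gamma+a$ in turn, apply Lemma \ref{avoid} to a path in $G$ from $z$ to $a$, and replace $U$ by the set $U'$ obtained. The total loss is small enough, because $s\leq2\sqrt h$ and
\[
cs+4c(cs+1)+6c\leq15c^2s\leq30c^2\sqrt h\leq h.
\]
So we end with a strong set $U\subseteq K\cap C$ such that $e_{\cS'}(U)>h+6c$ and every vertex of $\Gamma+a$ can reach $a$ in $G-U$. In particular $a\notin U$.

By Lemma \ref{two} there are a set $Y$ of size at most $c$ and disjoint strong sets $A,B\subseteq U-Y$, with no path between them in $D-Y$, such that $e_{\cS'}(A),e_{\cS'}(B)>h+4c$. We may assume that $a$ can reach $A$ in $G-B$. Put $G_1=B$, take an $(\{a\},B)$-path in $G$, and let $a_1$ be its last vertex. Applying Lemma \ref{avoid} to this path and to $A$, we get a strong set $G_0\subseteq A$ with $e_{\cS'}(G_0)>h$, and a path in $G$ from $a$ to $a_1$ which meets $G_0\cup G_1$ only in $a_1$. Let $a_0$ be the last vertex of an $(\{a\},G_0)$-path in $G-B$. Now i), ii) and iii) hold.

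It remains to prove iv). Let $z\in G\cap\partial K$. Every path in $G$ from $z$ to $K$ meets $\Gamma$, since $K$ is a strong component of $G-\Gamma$. Hence $z$ can reach $\Gamma$ in $G-K$, and so it can reach $a$ in $G-U$. By iii), $z$ is a fork. If a strong set $C'\subseteq G_0\cup G_1$ is not in $\cS'$, then $G$ has $q$ paths from $C'$ to $Z$ which are disjoint outside $C'$. Each of them leaves $K$ and therefore contains a fork.
\end{proof}

\begin{definition}
An {\bf $n$-skeleton} in $D$ assigns a strong set $G_u$ and a vertex $a_u\in G_u$ to each node $u$ of the complete binary tree of height $n$, such that the following hold for every internal node $u$, with children $u0$ and $u1$.
\begin{description}
\item[\textnormal{S1)}] $G_{u0}$ and $G_{u1}$ are disjoint subsets of $G_u$.
\item[\textnormal{S2)}] $a_u$ belongs to the set $S_u$ of forks defined by $G_u,G_{u0},G_{u1},a_{u0},a_{u1}$.
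\item[\textnormal{S3)}] $G_u$ contains pairwise disjoint paths $P(\ell,u)$, one for each leaf $\ell$ below $u$, such that $P(\ell,u)$ goes from $G_\ell$ to $S_u$ and avoids $G_v$ whenever $v$ is not an ancestor of $\ell$.
\end{description}
\end{definition}

\begin{lemma}\label{skeleton}
If $e(D)>6^n\max\{(c+1)2^n,900c^4\}$, then $D$ has an $n$-skeleton.
\end{lemma}

\begin{proof}
Put $q=(c+1)2^n$ and $h_0=\max\{q,900c^4\}$. Give the root the empty family, a strong component of $D$ with the largest value of $e$, and any vertex of that component. Then apply Lemma \ref{step} repeatedly, from the root downwards. Each node $u$ at distance $i$ from the leaves receives $G_u$, $a_u$ and a family $\cS_u$ with $e_{\cS_u}(G_u)>6^ih_0$. Each internal node also receives a set $Y_u$. Conditions S1) and S2) hold.

Let $Y^*$ be the union of all the sets $Y_u$, so $|Y^*|\leq c2^n$. Call a path which starts in the set $G_\ell$ of a leaf $\ell$ {\bf clean} if its other vertices avoid $Y^*$. Such a path avoids $Y_w$ for every proper ancestor $w$ of $\ell$. By Lemma \ref{step}ii) it therefore avoids $G_v$ whenever $v$ is not an ancestor of $\ell$.

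Fix an internal node $u$ and let $\ell$ be a leaf below $u$. Since $e_{\cS_\ell}(G_\ell)>0$, we have $G_\ell\notin\cS_\ell$. The families grow as we descend, so Lemma \ref{step}iv) gives $q$ $(G_\ell,S_u)$-paths in $G_u$ which are disjoint outside $G_\ell$. At least $2^n$ of them are clean.

Take the union of these clean paths over all leaves $\ell$ below $u$, and shrink each $G_\ell$ to a single vertex. No arc enters a shrunken vertex. A set with fewer vertices than there are leaves below $u$ misses some shrunken vertex and also one of its $2^n$ paths. By Menger's theorem there are disjoint paths from all the shrunken vertices to $S_u$. These paths are clean, which proves S3).
\end{proof}

\section{Binary trees in digraphs of large DAG-width}\label{trees}

In a skeleton, the paths $P(\ell,u)$ belonging to different nodes $u$ may cross each other arbitrarily. We now show that this can be repaired. Either many of the paths to a node can be added without crossings, or a single one of them crosses so much that it can serve many leaves at once.

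\begin{lemma}\label{clean}
Let $t\geq1$ and $n=4^{t+2}$. If $D$ has an $n$-skeleton, then $B_t$ is a half-integral butterfly minor of $D$.
\end{lemma}

\begin{proof}
Call a set $O$ {\bf admissible} for a leaf $\ell$ of the skeleton if $G_\ell\subseteq O$, every vertex of $O$ can be reached from $a_\ell$ inside $O$, and $O$ avoids $G_v$ whenever $v$ is not an ancestor of $\ell$. Put $m_0=1$ and $m_{j+1}=12n^4m_j^2$. Then $m_t\leq(12n^4)^{2^t}\leq2^{(8t+20)2^t}\leq2^n$. We prove the following by induction on $j$.

\medskip
\noindent{\bf Claim.} Let $L$ be a set of at least $m_j$ leaves below a node $u$, and let $O_\ell$, $\ell\in L$, be pairwise disjoint admissible sets. Then $B_j$ has a model with the following properties.
\begin{description}
\item[\textnormal{1)}] The leaves of $B_j$ correspond to distinct leaves $\ell\in L$. Their roots are the vertices $a_\ell$, and their out-sets are pairwise disjoint admissible sets $O'_\ell$ with $O_\ell\subseteq O'_\ell\subseteq O_\ell\cup G_u$.
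\item[\textnormal{2)}] The sets $\{r_x\}$ and $I_x-r_x$ for all $x\in V(B_j)$, together with the sets $O_x-r_x$ for the non-leaves $x$, are pairwise disjoint subsets of $G_u$.
\item[\textnormal{3)}] The in-set of the top vertex of $B_j$ contains $a_u$.
\end{description}

By 1) and 2) such a model has congestion at most two. So the lemma follows by taking $j=t$, the root as $u$, all leaves as $L$, and $O_\ell=G_\ell$.

For $j=0$ choose any $\ell\in L$. Use $O_\ell$ as the out-set and a path from $a_u$ to $a_\ell$ in $G_u$ as the in-set.

Suppose the claim holds for $j$ and that $|L|\geq m_{j+1}$. Then $u$ is an internal node. Put $m=m_j$ and $d=n^2m+1$, and note that $|L|\geq3d^2$. Define an auxiliary digraph on $L$ with an arc from $\ell'$ to $\ell\neq\ell'$ when $P(\ell',u)$ meets $O_\ell$. We choose a leaf $\ell^*\in L$ and a set $L'\subseteq L-\ell^*$ of size $d$ as follows.

If some leaf has at least $d$ out-neighbours, let $\ell^*$ be this leaf and let $L'$ consist of $d$ of its out-neighbours.

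Otherwise the underlying graph has average degree at most $2d-2$. It therefore has an independent set of size at least $|L|/(2d-1)\geq d+1$. Let $L'+\ell^*$ be an independent set of size $d+1$, and add the vertices of $P(\ell,u)$ to $O_\ell$ for every $\ell\in L'$. By independence and S3), these sets remain admissible and pairwise disjoint.

In both cases every $O_\ell$ with $\ell\in L'$ now meets $P(\ell^*,u)$ or $S_u$.

At most $n$ subtrees hang off the tree path from $u$ to $\ell^*$, so one of them contains more than $nm$ leaves of $L'$. In this subtree there is a node $v$ such that each of its two children has at least $m$ leaves of $L'$ below it. Indeed, otherwise we could walk down to a leaf, always moving to the child with more leaves of $L'$, and lose fewer than $m$ of them in each of fewer than $n$ steps. Note that $v$ is below $u$ and is not an ancestor of $\ell^*$.

The top vertex of $B_{j+1}$ gets the root $a_v$. Its in-set $I$ consists of all vertices which can reach $a_v$ in $(G_u-G_v)+a_v$. By applying S2) at the nodes between $u$ and $v$ we see that $S_u\subseteq I$, and in particular $a_u\in I$. The path $P(\ell^*,u)$ lies in $G_u-G_v$ and ends in $S_u$, so it is also contained in $I$. Hence $I$ meets $O_\ell$ for every $\ell\in L'$. The out-set $O$ of the top vertex consists of all vertices reachable from $a_v$ in $G_v-(G_{v0}\cup G_{v1})$. By S2) there are arcs from $O$ to $a_{v0}$ and to $a_{v1}$.

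For $i=0,1$, apply the induction hypothesis to $vi$ and the leaves of $L'$ below it. This gives two models of $B_j$. The leaf out-sets of the first model avoid $G_{v1}$ and have only gained vertices in $G_{v0}$, and the symmetric statement holds for the second model. So all leaf out-sets are pairwise disjoint, and each of them meets $I$. By 3), $O$ has an arc to the in-set of the top vertex of each model. The five sets $I-a_v$, $\{a_v\}$, $O-a_v$, $G_{v0}$ and $G_{v1}$ are pairwise disjoint subsets of $G_u$. Thus we have a model of $B_{j+1}$ satisfying 1), 2) and 3).
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
There is a function $f$ such that, for every $t\geq1$, every digraph of DAG-width at least $f(t)$ contains $B_t$ as a half-integral butterfly minor. Conversely, every digraph which contains $B_t$ as a half-integral butterfly minor has DAG-width at least $t/2$.
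\end{theorem}

\begin{proof}
The second statement follows from Lemma \ref{lower}. For the first, put $c=c(2^{t+1})$ and $n=4^{t+2}$, and suppose that $B_t$ is not a half-integral butterfly minor of $D$. By Lemma \ref{complete}, $D$ has no haven of order $c+1$. By Lemma \ref{clean} it has no $n$-skeleton. So Lemma \ref{skeleton} gives $e(D)\leq6^n\max\{(c+1)2^n,900c^4\}$. By Lemma \ref{dagw} the DAG-width of $D$ is at most $2^{O(4^t)}c^8$.
\end{proof}

\begin{corollary}
A class of digraphs has bounded DAG-width if and only if there is a $t$ such that none of its members contains $B_t$ as a half-integral butterfly minor.\qed
\end{corollary}

The robber of Lemma \ref{lower} also escapes from cops who do not play monotonically. So Theorem \ref{main} bounds the cost of monotonicity, a question studied in \cite{ordyniak,amiri}.

\begin{corollary}\label{cost}
If $\cn(D)\leq k$, then $D$ has DAG-width less than $f(2k+1)$.\qed
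\end{corollary}

\section{Half-integrality is necessary}

It is natural to hope for a version of Theorem \ref{main} with ordinary butterfly minors, at the price of replacing $B_t$ by a finite list of digraphs whose DAG-width tends to infinity with $t$. The next theorem rules this out.

\begin{theorem}\label{nolist}
For all $k,n\geq1$ there is a digraph of DAG-width at least $k$ in which every butterfly minor with at most $n$ vertices has DAG-width less than $f(7)$.
\end{theorem}

\begin{proof}
Put $t=2k$ and $r=n^2+2$. We construct $D$ from the nodes of the complete binary tree of height $t$. For each node $v$ of depth $j\geq1$, with parent $p$, add a {\bf block} of vertices $(v,i,x)$, where $1\leq i\leq r$ and $0\leq x<j$. We call $i$ the row and $x$ the column of such a vertex. The {\bf forward arcs} of the block form a path from $p$ to $v$ which visits the block in lexicographic order of $(i,x)$. We also add the following arcs:
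\begin{itemize}
\item from $(v,i+1,x)$ to $(v,i,x)$, for all $i<r$ and all $x$;
\item from $(v,1,x)$ to $(p,r,x)$ for $x<j-1$, and from $(v,1,j-1)$ to $p$;
\item if $v$ is a leaf, from $v$ to $(v,r,x)$ for all $x$.
\end{itemize}

For a node $u$ of depth $x$, let $r_u=u$. Let $O_u$ consist of $u$ and the blocks of its children. Let $I_u$ consist of $u$ and column $x$ of the blocks of all nodes strictly below $u$. This is a model of $B_t$ of congestion two, so $D$ has DAG-width at least $k$.

Let $H$ be a butterfly minor of $D$ with at most $n$ vertices, and let $M$ be a minimal subdigraph of $D$ containing a model of $H$ of congestion one. Then $M$ consists of an in-tree and an out-tree for each vertex of $H$, and one connecting arc for each arc of $H$. Only vertices of the in-trees can have in-degree at least two. An in-tree entered by $m\geq1$ connecting arcs has fewer than $m$ such vertices, since each of its leaves is the head of a connecting arc. Hence $M$ has fewer than $n^2$ vertices of in-degree at least two.

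Suppose that a strong component of $M$ meets both row 1 and row $r$ of the block of some node $v$. For $1<i\leq r$ let $L_i$ consist of rows $i,\ldots,r$ of this block, all nodes below $v$, and the blocks of all nodes strictly below $v$. The only arc entering $L_i$ is the forward arc into $(v,i,0)$. So a path in $M$ from row 1 to row $r$ uses the forward arc into every vertex of rows $2,\ldots,r-1$. For $1<i<r$ the component also contains an arc leaving $L_{i+1}$, and this is a non-forward arc into row $i$. This gives $r-2=n^2$ vertices of in-degree at least two, a contradiction.

Thus every strong component of $M$ misses a row of every block. Each row separates the underlying graph of $D$ into the part above it and the part below it. So the component lies in the union of one node $p$, its block (if it has one), and the blocks of its children. After we delete $p$ from this union, every strong component lies inside one block. A block is a path in which all other arcs point backwards, and two cops can sweep it monotonically from its last vertex to its first. Hence $M$ has DAG-width at most 3. By Lemma \ref{lower} we get $\cn(H)\leq3$, and Corollary \ref{cost} completes the proof.
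\end{proof}

\section{Concluding remarks}

The proof of Theorem \ref{main} gives $f(t)\leq2^{O(4^t)}c(2^{t+1})^8$. The function $c$ of Theorem \ref{wall} can be taken to be elementary \cite{elementary}, and by a recent preprint \cite{campos} it can be taken to be polynomial. With the latter bound we obtain $f(t)\leq2^{O(4^t)}$. In the other direction $f(t)\geq2^t$, because the complete digraph on $2^t-1$ vertices has DAG-width $2^t-1$ and is too small to contain a model of $B_t$ of congestion two. We have not closed this gap. The second exponential comes from Lemma \ref{clean}, where we take a square root of the number of leaves at every level.

\begin{problem}
Does Theorem \ref{main} hold with $f(t)=2^{O(t)}$, that is, with a bound which is polynomial in the order of $B_t$?
\end{problem}

Our proof chooses a smallest lost position of a game, and it does not give a fixed-parameter algorithm.

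\begin{problem}
Is there an algorithm which, in time $g(t)|V(D)|^{O(1)}$ for some function $g$, either finds $B_t$ as a half-integral butterfly minor of $D$ or correctly reports that $D$ has DAG-width at most $g(t)$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{amiri} S.~Akhoondian Amiri, {\L}.~Kaiser, S.~Kreutzer, R.~Rabinovich and S.~Siebertz. Graph searching games and width measures for directed graphs. In {\em STACS 2015}, pages 34--47. See also arXiv:1408.4745.

\bibitem{bang2009} J.~Bang-Jensen and G.~Gutin. {\em Digraphs: Theory, Algorithms and Applications}. Second edition, Springer, 2009.

\bibitem{larsen} J.~Bang-Jensen and T.~M. Larsen. DAG-width and circumference of digraphs. arXiv:1502.03241, 2015.

\bibitem{berwanger} D.~Berwanger, A.~Dawar, P.~Hunter, S.~Kreutzer and J.~Obdr\v{z}\'alek. The DAG-width of directed graphs. {\em J. Combin. Theory Ser. B}, 102:900--923, 2012.

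\bibitem{forest} D.~Bienstock, N.~Robertson, P.~D. Seymour and R.~Thomas. Quickly excluding a forest. {\em J. Combin. Theory Ser. B}, 52:274--283, 1991.

\bibitem{crusade} D.~Bienstock and P.~D. Seymour. Monotonicity in graph searching. {\em J. Algorithms}, 12:239--245, 1991.

\bibitem{birmele} E.~Birmel\'e. Tree-width and circumference of graphs. {\em J. Graph Theory}, 43:24--25, 2003.

\bibitem{campos} V.~Campos, A.~Ibiapina, R.~Lopes, R.~Nogueira and I.~Sau. Toward a human-friendly proof of a polynomial bound for the Directed Grid Theorem. arXiv:2611.34710, 2026.

\bibitem{erde} J.~Erde. Directed path-decompositions. {\em SIAM J. Discrete Math.}, 34:415--430, 2020.

\bibitem{elementary} M.~Hatzel, S.~Kreutzer, M.~G. Milani and I.~Muzi. Cycles of well-linked sets II: an elementary bound for the Directed Grid Theorem. arXiv:2602.11716, 2026.

\bibitem{cyclerank} M.~Hatzel, O.~Kwon, M.~Lee and S.~Wiederrecht. Unavoidable butterfly minors in digraphs of large cycle rank. Preprint, 2025.

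\bibitem{johnson} T.~Johnson, N.~Robertson, P.~D. Seymour and R.~Thomas. Directed tree-width. {\em J. Combin. Theory Ser. B}, 82:138--154, 2001.

\bibitem{halfgrid} K.~Kawarabayashi, Y.~Kobayashi and S.~Kreutzer. An excluded half-integral grid theorem for digraphs and the directed disjoint paths problem. In {\em STOC 2014}, pages 70--78.

\bibitem{grid} K.~Kawarabayashi and S.~Kreutzer. The directed grid theorem. In {\em STOC 2015}, pages 655--664. Full version arXiv:1411.5681.

\bibitem{kintali} S.~Kintali. Directed width parameters and circumference of digraphs. arXiv:1401.2662, 2014.

\bibitem{ordyniak} S.~Kreutzer and S.~Ordyniak. Digraph decompositions and monotonicity in digraph searching. arXiv:0802.2228, 2008.

\bibitem{obdrzalek} J.~Obdr\v{z}\'alek. DAG-width: connectivity measure for directed graphs. In {\em SODA 2006}, pages 814--821.

\bibitem{reed} B.~Reed. Introducing directed tree width. {\em Electron. Notes Discrete Math.}, 3:222--229, 1999.

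\bibitem{robertson} N.~Robertson and P.~D. Seymour. Graph minors. V. Excluding a planar graph. {\em J. Combin. Theory Ser. B}, 41:92--114, 1986.

\end{thebibliography}
\end{document}
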